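\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\cH{\mathcal{H}}
\def\cB{\mathcal{B}}
\def\cM{\mathcal{M}}
\def\cX{\mathcal{X}}
\def\bB{\mathbf{B}}
\def\bi{\mathbf{i}}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}

\title[An $sl_k$ stable homotopy type]{Sheaves of spectra on flag varieties and an $sl_k$ Khovanov stable homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short construction of an $sl_k$ Khovanov stable homotopy type and prove that it is a link invariant. Hu, Kriz and Somberg obtained such an invariant at primes large relative to $k$ by developing Lie theory over the sphere spectrum. We use sheaves of spectra on flag varieties instead. No prime is inverted, and the homology of the spectrum is integral $sl_k$ Khovanov--Rozansky homology.
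\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is a short proof of the theorem of Hu, Kriz and Somberg \cite{hks} that $sl_k$ Khovanov homology lifts to a link invariant with values in stable homotopy types. For every $k\geq 2$ and every braid word, we construct a cube of finite wedges of spheres which lifts the integral $sl_k$ cube of resolutions. Theorem \ref{tmain} says that its totalization $\cX_k(L)$ depends only on the closure $L$ of the braid, has the $sl_k$ homology of $L$ as its integral homology, and takes split unions to smash products. The construction of \cite{hks} takes place after completion at a prime $p\gg k$. Ours is integral, and so may be completed at any prime.

\vspace{3mm}
Khovanov's categorification of the Jones polynomial \cite{kh} was extended to $sl_k$ by Khovanov and Rozansky \cite{kr}. Sussan \cite{sussan} and Mazorchuk and Stroppel \cite{ms} gave constructions using category $\mathcal{O}$, following Bernstein, Frenkel and Khovanov \cite{bfk}. These theories agree up to grading conventions \cite{mw}, and foams provide their integral form \cite{qr,rw}.

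For $k=2$, stable homotopy refinements were found by Lipshitz and Sarkar \cite{ls} and by Hu, D.~Kriz and I.~Kriz \cite{hkk}; see also \cite{lls}. For general $k$, Jones, Lobb and Sch\"utz \cite{jls} treated matched diagrams. Kitchloo \cite{kitchloo} constructed a filtered equivariant spectrum from which $sl_k$ homology arises through a spectral sequence in twisted cohomology, and Liu \cite{liu} lifted Soergel bimodules and their braiding to complex oriented ring spectra. To our knowledge, \cite{hks} is the only earlier construction of an $sl_k$ homotopy type for all $k$ and all links. It builds Lie algebras, Verma modules, Harish-Chandra pairs and Zuckerman functors over the sphere spectrum $S$, and then verifies five diagram relations.

\vspace{3mm}
Some limits of the present paper should be stated. We prove the theorem about links, and do not recover the Lie theory over $S$ or the tangle functors through which it is reached in \cite{hks}. As there, only one of the two gradings survives. For us it is the homological grading of the cube, as in \cite{ls}, so a circle is assigned a wedge of $k$ copies of $S$. In \cite{hks} a circle contributes spheres of dimensions $0,2,\dots,2k-2$. We do not compare our spectrum with those of \cite{hks} or \cite{ls}.

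\vspace{3mm}
We now describe the method. Over $\C$, a regular block of parabolic category $\mathcal{O}$ is a category of perverse sheaves on a flag variety, and sheaves can be given values in spectra with no new foundations. We follow the version of \cite{ms}, Koszul dual to Sussan's, in which a crossing is resolved by a translation functor. Geometrically, this is convolution with a monodromic tilting sheaf \cite{by,taylor,ee}. Tilting sheaves have no higher $\Ext$ groups, so they lift to $S$, together with their morphisms, by ordinary obstruction theory. This gives the cube and the braid relations.

To close a braid on $n$ strands, we need an object $C$ representing $n$ nested cups. As in \cite{sussan,ms,ckm}, a downward strand is traded for $k-1$ upward ones. The main observation is that $C$ is projective in a suitable sense, and is therefore determined by the ranks of its stalks. So $C$ does not depend on how the cups were moved into nested position, and invariance under conjugation follows. The functor $K\mapsto\Map(C,K*C)$ is a wedge of $(k-1)!^n$ copies of the functor we want, and Demazure operators split off one copy.

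It remains to recognize the answer. We show that the $sl_k$ state spaces are determined, as a functor, by their ranks and their value on a union of circles. This is a form of the universal construction \cite{bhmv,rw}. Stabilization is then checked on homology, as Reidemeister moves are in \cite{ls}.

Besides standard facts on sheaves and polynomial rings, we quote two results, Theorems \ref{tee} and \ref{tfoam}. The first describes tilting sheaves with coefficients in $\Z$. The second lists basic properties of the state spaces which we are lifting. Neither involves spectra. We use no result of \cite{hks}, and we do not assume the invariance of $sl_k$ homology.

\vspace{3mm}
Section \ref{shecke} lifts Soergel bimodules to $S$, and Section \ref{scups} constructs the cups. Section \ref{sstate} lifts the state spaces. In Section \ref{scube} we define the homotopy type and prove its invariance.

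\section{Sheaves of spectra and the Hecke category}\label{shecke}

\subsection{Basic setup}

Fix $k\geq2$. We write $[1]$ for suspension, $\Map$ for mapping spectra, and $[A,A']$ for $\pi_0\Map(A,A')$. Call a spectrum {\em free} if it is a finite wedge of copies of $S$. By the Hurewicz theorem, this means that it is bounded below and that its homology is finitely generated, free, and concentrated in degree $0$. So free spectra are closed under extensions and retracts, and for them $\pi_0=H_0$.

For a manifold $Y$, let $Sh(Y)$ be the stable $\infty$-category of sheaves of spectra on $Y$. We use the functors $f^*,f_!,f^!$ with the base change, projection and K\"unneth formulas \cite{volpe}. Equivalences are detected on stalks, and a sheaf with $j$-connective stalks has $(j-\dim Y)$-connective sections over every open set \cite[Section 7.2]{htt}. All our sheaves will have uniformly bounded below stalks. The {\em linearization} $A^\Z=A\wedge H\Z$ is a complex of sheaves of abelian groups, and its formation commutes with $f^*$ and $f_!$.

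\begin{lemma}\label{llift}
Suppose that $\Ext^j(A^\Z,A'^\Z)=0$ for $j>0$. Then the map $[A,A']\to\Hom(A^\Z,A'^\Z)$ is bijective. If in addition $A^\Z\cong A'^\Z$, then $A\simeq A'$.
\end{lemma}

\begin{proof}
By the connectivity estimate, $A'$ is the limit of the tower $A'\wedge\tau_{\leq j}S$. The groups $\pi_jS$ are finitely generated, so the $j$th layer of the resulting tower for $\Map(A,A')$ is
$$\RHom(A^\Z,A'^\Z)\otimes^L\pi_jS\,[j].$$
This is $j$-connective, which gives the first claim. A lift of an isomorphism is an equivalence by the Hurewicz theorem on stalks.
\end{proof}

For a map $f:Z\to Y$ from a contractible complex manifold, put $\cl{Z}=f_!\omega_Z$, where $\omega_Z\simeq S[2\dim_\C Z]$ is the dualizing sheaf. A map $Z\to Z'$ over $Y$ induces a map $\cl{Z}\to\cl{Z'}$. If $Z\to Z'$ is a smooth fiber bundle, then its fibers are contractible, and this map is an equivalence.

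Let $G=GL_N(\C)$ act on $Y$ by $a:G\times Y\to Y$. The convolution of $K\in Sh(G)$ and $A\in Sh(Y)$ is $K*A=a_!(K\times A)$, where $\times$ denotes the external smash product. It is associative, and $\cl{Z}*\cl{Z'}\simeq\cl{Z\times Z'}$. Let $\bB\subset G$ be the upper triangular subgroup and $\widetilde\bB$ its universal cover, a contractible group. For a permutation matrix $w$, put
$$e=\cl{\widetilde\bB},\qquad P_w=e*\cl{w}*e.$$
We write $P_i$ for $P_{s_i}$, where $s_i=(i,i+1)$.

Multiplication in $\widetilde\bB$ is a fiber bundle, so $e$ is an idempotent algebra. Hence the sheaves of the form $e*K*e$ have a monoidal homotopy category with unit $e$. The deck transformation given by a loop in the $i$th diagonal entry defines an automorphism $t_i$ of $e$.

\subsection{Soergel bimodules}

Let $R=R_N=\Z[x_1,\dots,x_N]$, and let
$$\partial_if=\frac{f-s_if}{x_i-x_{i+1}}.$$
If $W\subseteq\Sigma_N$ is generated by some of the $s_i$, then $R$ is free of rank $|W|$ over $R^W$. Moreover, the form $(f,g)\mapsto\partial_W(fg)$ is perfect, where $\partial_W$ is the product of the $\partial_i$ along a reduced word for the longest element of $W$ \cite{demazure}.

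Put $B_i=R\otimes_{R^{s_i}}R$, and $B_\bi=B_{i_1}\otimes_R\dots\otimes_RB_{i_l}$ for a word $\bi=(i_1,\dots,i_l)$. Let $\cB_N$ be the monoidal category of retracts of finite sums of the bimodules $B_\bi$, with gradings ignored. The $R$-modules $\Hom(B_i,R)$ and $\Hom(R,B_i)$ are freely generated by
$$m(f\otimes g)=fg,\qquad z(1)=x_i\otimes1-1\otimes x_{i+1},$$
and $mz=x_i-x_{i+1}$.

\begin{lemma}\label{lomega}
Let $N=k$, $W=\Sigma_k$ and $\Omega=R\otimes_{R^W}R$. Then $\Omega$ is a self-dual object of $\cB_k$, and $\Omega\otimes_R\Omega\cong\Omega^{\oplus k!}$. The maps $\Omega\otimes_RB_i\to\Omega$ and $B_i\otimes_R\Omega\to\Omega$ induced by $m$ are split surjections with kernel isomorphic to $\Omega$.
\end{lemma}

\begin{proof}
Let $\bi$ be a reduced word for the longest element. Then $B_\bi$ is an algebra over the ring $\Omega$, and the functional
$$\tau(f_0\otimes\dots\otimes f_l)=f_0\,\partial_{i_1}(f_1\,\partial_{i_2}(\cdots\partial_{i_l}f_l))$$
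restricts to $1\otimes\partial_W$ on $\Omega$, where it defines a perfect form. So the condition that $\tau(r(b)\xi)=\tau(b\xi)$ for all $\xi\in\Omega$ defines an $\Omega$-linear retraction $r:B_\bi\to\Omega$.

Self-duality holds because induction and restriction along the Frobenius extension $R^W\subset R$ are biadjoint. For the remaining claims, expand the middle tensor factor $R$ in a basis over $R^W$, respectively in the basis $1,x_i$ over $R^{s_i}$.
\end{proof}

\subsection{Lifting to the sphere spectrum}

The complex $\Delta_w=P_w^\Z[-\ell(w)]$ is the extension by zero of a shift of the free local system on $\bB w\bB$, that is, of the regular representation of its fundamental group. In particular, it has no higher self-extensions. Let $\nabla_w$ be the $*$-extension of the same shifted local system. A complex is {\em tilting} if it is a finite iterated extension of objects $\Delta_w$, and also of objects $\nabla_w$. Let $\widehat R=\Z[t_1^{\pm1},\dots,t_N^{\pm1}]$, and define $\widehat\cB_N$ like $\cB_N$, with $\widehat R$ in place of $R$.

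\begin{theorem}[Eberhardt and Eteve]\label{tee}
We have $\Delta_v*\Delta_w\cong\Delta_{vw}$ when the lengths add, and $\nabla_{s_i}$ is inverse to $\Delta_{s_i}$ under convolution. Tilting complexes are closed under convolution, and $\Ext^j$ vanishes between them for $j\neq0$. They form a monoidal category equivalent to $\widehat\cB_N$, with $\widehat R$ acting on the unit $\Delta_1$ by monodromy. The complex $T_i^\Z$ corresponding to $\widehat R\otimes_{\widehat R^{s_i}}\widehat R$ fits into triangles
$$\Delta_{s_i}\to T_i^\Z\to\Delta_1,\qquad\Delta_1\to T_i^\Z\to\nabla_{s_i}.$$
\end{theorem}

This is the case $G=GL_N$ of \cite[Section 6]{ee}; see in particular Corollary 6.27 and Theorem 6.28 there. Over a field it is due to Taylor \cite{taylor}. The statement in \cite{ee} concerns sheaves on the double quotient of $G$ by the unipotent radical of $\bB$. That group is contractible, so a suitably shifted pullback to $G$ is fully faithful and monoidal.

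\begin{proposition}\label{phecke}
There is an additive monoidal functor from $\cB_N$ to the homotopy category of $e*Sh(G)*e$ which sends $x_i$ to $t_i-1$ and $B_i$ to a lift $T_i$ of $T_i^\Z$. The objects $P_i$ are invertible, $P_v*P_w\simeq P_{vw}$ when the lengths add, and there are cofiber sequences
\begin{equation}\label{eskein}
T_i\xrightarrow{m}e\to P_i,\qquad P_i^{-1}\to e\xrightarrow{z}T_i.
\end{equation}
\end{proposition}

\begin{proof}
Setting $t_i=1+x_i$ makes $\widehat R$ the localization of $R$ at a symmetric polynomial. This gives a monoidal functor $\cB_N\to\widehat\cB_N$. By adjunction, $\RHom(\Delta_{s_i},\Delta_1)=0=\RHom(\Delta_1,\nabla_{s_i})$. So the maps between $T_i^\Z$ and $\Delta_1$ in Theorem \ref{tee} generate the respective $\Hom$ modules, and after multiplying by units we may take them to be $m$ and $z$. The first triangle then gives
\begin{equation}\label{eext}
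\RHom(e^\Z,P_i^\Z)=\widehat R/(t_i-t_{i+1}),
\end{equation}
concentrated in degree $0$ and generated by the connecting map.

By Lemma \ref{llift}, the connecting map lifts to a map $e\to P_i$. Let $T_i$ be its fiber, and let $T_\bi=T_{i_1}*\dots*T_{i_l}$. By Lemma \ref{llift} again, linearization is fully faithful on the homotopy category of the $T_\bi$. Idempotents split by telescopes, so we obtain the functor and the first cofiber sequence. The fiber of $z$ linearizes to $\nabla_{s_i}[-1]$. The last part of Lemma \ref{llift} shows that it is inverse to $P_i$, and also that $P_v*P_w\simeq P_{vw}$.
\end{proof}

Let $\cH_N\subset Sh(G)$ be the thick subcategory generated by the $T_\bi$, including $T_\emptyset=e$. It is closed under convolution. Sending $\sigma_i$ to $P_i$ assigns to each braid $\beta$ an invertible object $P_\beta\in\cH_N$, well defined up to equivalence. We compose braids from right to left, and in $\sigma_i$ the left strand passes over the right one.

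Let $\Xi\in\cH_k$ be the image of $\Omega$. By Lemma \ref{lomega} and \eqref{eskein}, it is a self-dual retract of some $T_\bi$, and
\begin{equation}\label{exi}
\Xi*\Xi\simeq\Xi^{\vee k!},\qquad\Xi*P_i\simeq\Xi[1]\simeq P_i*\Xi.
\end{equation}

\subsection{External products}

Let $\mathbf{L}=GL_N\times GL_{N'}\subset GL_{N+N'}$. Let $\mathbf{U}$ be the unipotent radical of the block upper triangular group, let $q:\mathbf{UL}\to\mathbf{L}$ be the projection, and put $u=\cl{\mathbf{U}}$. Extending sheaves by zero, define
\begin{equation}\label{ebox}
K\boxtimes K'=q^!(K\times K')\simeq u*(K\times K')\simeq(K\times K')*u.
\end{equation}
Here $q^!\simeq q^*[2NN']$. Let $\sigma_{N,N'}$ be the braid in which the first $N$ strands pass in parallel over the last $N'$.

\begin{lemma}\label{lbox}
(a) The product $\boxtimes:\cH_N\times\cH_{N'}\to\cH_{N+N'}$ is associative, and is monoidal on homotopy categories. The functors $-\boxtimes e$ and $e\boxtimes-$ take $x_i$, $P_i$, $T_i$ to their namesakes on the corresponding strands.

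(b) Naturally in $K$ and $K'$,
$$P_{\sigma_{N,N'}}*(K\boxtimes K')\simeq(K'\boxtimes K)*P_{\sigma_{N,N'}}.$$
\end{lemma}

\begin{proof}
(a) Both triple products are given by $q^!$ for three blocks. Monoidality follows from \eqref{ebox}, since $u$ is an idempotent algebra and $u*(e\times e)\simeq e$. The claims about $x_i$ and $P_i$ follow from their definitions.

Let $T'$ be the image of a generator $T_j$, and let $i$ be the corresponding index. Then $T'$ fits into both sequences \eqref{eskein}. The second shows that $\Ext^1(e^\Z,T'^\Z)=0$. Hence the first exhibits $T'$ as the fiber of a generator of \eqref{eext}. The units of that ring are signed monomials, so they lift to automorphisms of $e$. Thus $T'\simeq T_i$.

(b) We have $P_{\sigma_{N,N'}}\simeq P_w$, where conjugation by $w$ exchanges the two blocks. The left hand side is
$$e*\cl{w}*(K\times K')*u\simeq e*(K'\times K)*\cl{w}*u\simeq(K'\boxtimes K)*\cl{w}*u.$$
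Taking $K$ and $K'$ to be the units gives $P_w\simeq e*\cl{w}*u$, so the last expression is also the right hand side.
\end{proof}

From now on we usually omit the symbol $*$.

\section{Flag varieties and cups}\label{scups}

\subsection{Standard objects}

Let $Y$ be the variety of all chains of subspaces
$$0=V_0\subseteq V_1\subseteq\dots\subseteq V_k=\C^N.$$
A {\em coloring} $c\in\{1,\dots,k\}^N$ determines the point $y_c\in Y$ at which $V_j$ is spanned by the basis vectors of color at most $j$. The $\bB$-orbits in $Y$ are the Schubert cells $Y_c=\bB y_c$. The cell $Y_c$ is an affine space of dimension
$$\ell(c)=\#\{i<i'\mid c_i>c_{i'}\}.$$
Put
$$M_c=\cl{Y_c}[-\ell(c)]\simeq e*\cl{y_c}[-\ell(c)],\qquad A(c)=A_{y_c}[-\ell(c)],$$
so that $M_c(c)\simeq S\simeq\Map(M_c,M_c)$. Deck transformations commute with the orbit map $\widetilde\bB\to Y_c$, so each $x_i$ acts on $M_c$ by zero.

Let $\cM_N\subset Sh(Y)$ consist of the sheaves which are constant on each cell and have finite stalks. Such a sheaf $A$ is an iterated extension of the objects $A(c)\wedge M_c$. Call $A$ {\em flat} if every $A(c)$ is free, or equivalently if $A$ is an iterated extension of objects $M_c$.

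We regard the colorings as an orthonormal basis of $(\Z^k)^{\otimes N}$, and define the character
$$\ch A=\sum_c\chi(A_{y_c})\,c.$$
If $A$ is flat, the rank of $A(c)$ is the absolute value of the coefficient of $c$.

\begin{lemma}\label{laction}
If $c_i=c_{i+1}$, then $P_iM_c\simeq M_c$ and $T_iM_c=0$. If $c_i<c_{i+1}$, then $P_iM_c\simeq M_{s_ic}[1]$. If $c_i\neq c_{i+1}$, then $T_iM_c$ is an extension of $M_c$ and $M_{s_ic}$, in some order.
\end{lemma}

\begin{proof}
Suppose that $c_i\leq c_{i+1}$. Then the $i$th simple root subgroup fixes $y_c$, so $s_iY_c\subseteq Y_{s_ic}$. The action map $\widetilde\bB\times s_iY_c\to Y_{s_ic}$ is equivariant with homogeneous target, hence is a fiber bundle. Thus $P_i\cl{Y_c}\simeq\cl{Y_{s_ic}}$, which gives the claims about $P_i$.

If $c_i=c_{i+1}$, then by \eqref{eskein} the sheaf $T_iM_c$ is both the fiber and the cofiber of self-maps of $M_c$. The fiber of a self-map of $S$ is connective only if it is zero, so $T_iM_c=0$. For the last claim, use the first sequence in \eqref{eskein} if $c_i<c_{i+1}$, and the second if $c_i>c_{i+1}$.
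\end{proof}

Thus $\cH_N$ acts on $\cM_N$. On characters, $T_i$ acts by $1-s_i$ and $P_i^{\pm1}$ acts by $s_i$. Call $K\in\cH_N$ {\em flat} if it preserves flat objects; it is enough to test this on the $M_c$. Products and retracts of flat objects of $\cH_N$ are flat. In particular, all the $T_\bi$ are flat.

\begin{lemma}\label{ldiag}
Let $cc'$ be the concatenation of two colorings. Naturally in $K\in\cH_N$ and $K'\in\cH_{N'}$,
$$((K\boxtimes K')M_{cc'})(cc')\simeq(KM_c)(c)\wedge(K'M_{c'})(c').$$
\end{lemma}

\begin{proof}
The stabilizer $\mathbf{Q}_c$ of $y_c$ consists of the invertible matrices $g$ with $g_{ii'}=0$ whenever $c_i>c_{i'}$. By base change,
$$(KM_c)(c)\simeq\Gamma_!(\mathbf{Q}_c,K)[-2\ell(c)],$$
where $\Gamma_!$ denotes compactly supported sections. The projection $\mathbf{Q}_{cc'}\cap\mathbf{UL}\to\mathbf{Q}_c\times\mathbf{Q}_{c'}$ is a trivial bundle with fiber $\C^{NN'-d}$, where $d=\ell(cc')-\ell(c)-\ell(c')$. Hence
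$$\Gamma_!(\mathbf{Q}_{cc'},K\boxtimes K')\simeq\Gamma_!(\mathbf{Q}_c,K)\wedge\Gamma_!(\mathbf{Q}_{c'},K')[2d],$$
and the shifts cancel.
\end{proof}

\subsection{Cables}

A {\em cable} is a set of $k$ consecutive strands. We place $\Xi$ on a cable by forming $e\boxtimes\Xi\boxtimes e$. This is a retract of some $T_\bi$, so it is flat.

\begin{lemma}\label{lcable}
Let $\Xi'$ be $\Xi$ placed on a cable. It acts on characters by the antisymmetrizer $\sum_{w\in\Sigma_k}\sgn(w)w$ of the cable. The object $\Xi'M_c$ is unchanged when the colors in the cable are permuted, and it vanishes if two of them agree.
\end{lemma}

\begin{proof}
The nonzero tilting complex $\Xi^\Z$ is an iterated extension of objects $\Delta_w$, say with multiplicities $n_w$. So $\Xi'$ acts by $\sum n_w\sgn(w)w$. Apply \eqref{exi} to $M_{(1,\dots,k)}$ and take characters. The relation $P_i\Xi\simeq\Xi[1]$ shows that all the $n_w$ are equal, and the relation for $\Xi\Xi$ then shows that they equal $1$.

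If $c_i<c_{i+1}$ within the cable, then $\Xi'M_{s_ic}\simeq\Xi'P_iM_c[-1]\simeq\Xi'M_c$. Finally, a flat object with zero character vanishes.
\end{proof}

A {\em pass} of sign $\epsilon=\pm1$ is a braid $\sigma_{k,1}^\epsilon$ or $\sigma_{1,k}^\epsilon$, placed on $k+1$ consecutive strands. It moves one strand over or under a cable.

\begin{lemma}\label{lpass}
Let $\pi$ be a pass of sign $\epsilon$, and let $\Xi'$ and $\Xi''$ be $\Xi$ placed on its cable before and after the pass. Then $P_\pi\Xi'\simeq\Xi''P_\pi$, and the shift of this object by $-\epsilon(k-1)$ is flat.
\end{lemma}

\begin{proof}
The equivalence is Lemma \ref{lbox}(b). Number the strands involved $1,\dots,k+1$. We treat a strand moving to the left, so that $\pi=\sigma_1^\epsilon\cdots\sigma_k^\epsilon$ and $\Xi''$ sits on the strands $2,\dots,k+1$. For the other direction, reverse the numbering.

Consider $P_\pi\Xi'M_c$. By Lemma \ref{lcable}, we may assume that $c_1,\dots,c_k$ are distinct. Then every color occurs among them, and we may reorder them so that $c_k=c_{k+1}$. Thus $P_k^\epsilon M_c\simeq M_c$.

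Put $c^k=c$ and $c^i=s_ic^{i+1}$ for $1\leq i<k$. Then $c^i$ has equal colors in positions $i$ and $k+1$. Put $L_i=\Xi''P_1^\epsilon\cdots P_{i-1}^\epsilon$. For $i<k$, the object $P_1^\epsilon\cdots P_{i-1}^\epsilon M_{c^{i+1}}$ is built from shifts of objects $M_{c'}$ with $c'_{i+1}=c'_{k+1}$. Therefore $L_iM_{c^{i+1}}=0$. By \eqref{eskein} and Lemma \ref{laction},
$$L_{i+1}M_{c^{i+1}}=L_iP_i^\epsilon M_{c^{i+1}}\simeq L_iT_iM_{c^{i+1}}[\epsilon]\simeq L_iM_{c^i}[\epsilon].$$
So $\Xi''P_\pi M_c\simeq L_kM_{c^k}\simeq\Xi''M_{c^1}[\epsilon(k-1)]$, and $\Xi''M_{c^1}$ is flat.
\end{proof}

\subsection{Adjacent cups}

Now let $N=kn$, and divide the strands into $n$ cables. Let $c_0$ be the coloring which is $(k,k-1,\dots,1)$ on each cable. Put
$$\Theta=\Xi\boxtimes\dots\boxtimes\Xi,\qquad C_0=\Theta M_{c_0},\qquad E_n(K)=\Map(C_0,KC_0)$$
for $K\in\cH_{kn}$. We think of $C_0$ as $n$ cups placed side by side. Let $J\subset R_{kn}$ be the ideal generated by the homogeneous symmetric polynomials of positive degree in the variables of each cable.

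\begin{proposition}\label{pcup}
(a) Naturally in $A\in\cM_{kn}$, we have $\Map(C_0,A)\simeq(\Theta A)(c_0)$. The Euler characteristic of this spectrum is the inner product $(\ch C_0,\ch A)$.

(b) Naturally in $K$ and $K'$, we have $E_{n+n'}(K\boxtimes K')\simeq E_n(K)\wedge E_{n'}(K')$.

(c) The action of $R_{kn}$ on $C_0\simeq eC_0$ induces a ring isomorphism $R_{kn}/J\cong[C_0,C_0]$.
\end{proposition}

\begin{proof}
(a) Since $\Theta$ is self-dual, $\Map(C_0,A)\simeq\Map(M_{c_0},\Theta A)$. Taking stalks gives a map from this to $(\Theta A)(c_0)$. By Lemma \ref{lcable}, $\Theta A$ is built from shifts of the $M_c$ with $c$ injective on each cable. If such a $c$ differs from $c_0$, then $\ell(c)<\ell(c_0)$. Then the closure of $Y_c$ misses $Y_{c_0}$, so $\Map(M_{c_0},M_c)=0=M_c(c_0)$. Hence our map is an equivalence. The Euler characteristic is as stated because the antisymmetrizers are self-adjoint.

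(b) By (a), $E_n(K)\simeq(\Theta K\Theta M_{c_0})(c_0)$. Apply Lemma \ref{ldiag}.

(c) First let $n=1$ and $W=\Sigma_k$. Consider the additive functor on $\cB_k$ given by $K\mapsto\pi_0((KM_{c_0})(c_0))$. By Lemma \ref{lcable} it takes $\Omega$ to $\Z$. The right action of each $x_i$ becomes zero, because $x_i$ acts by zero on $M_{c_0}$. By (a), $[C_0,C_0]$ is the value of this functor on
$$\Omega\otimes_R\Omega=R\otimes_{R^W}R\otimes_{R^W}R,$$
with $R$ acting on the middle factor. Expanding that factor in a basis over $R^W$, we see that the value is $\Z\otimes_{R^W}R=R/J$.

The spectrum $E_1(e)$ is free by (a). So by (b), $[C_0,C_0]\cong R_{kn}/J$ as a module for every $n$. Finally, an $R_{kn}$-algebra which is cyclic as a module is generated by its unit. Indeed, if $g$ is a generator, $1=fg$ and $g^2=f'g$, then $g=fg^2=f'\cdot1$.
\end{proof}

\subsection{Uniqueness of cups}

Call a braid on $kn$ strands {\em admissible} if it is a product of passes $\pi_l\cdots\pi_1$ with the following property: each $\pi_j$ moves a strand across one of the $n$ original cables, and no strand of that cable was the moving strand of an earlier pass. Any braid $b$ carries the $n$ cables to an unordered partition of the $kn$ positions. We call it the {\em partition of $b$}.

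\begin{proposition}\label{punique}
If $b$ is admissible, then a shift $C_b$ of $P_bC_0$ is flat, and $\Map(C_b,A)$ is free of rank $(\ch C_b,\ch A)$ for every flat $A$. If $b$ and $b'$ are admissible and have the same partition, then $C_b\simeq C_{b'}$.
\end{proposition}

\begin{proof}
Let $\Xi_j$ be $\Xi$ placed on the cable of $\pi_j$, just before that pass. Each earlier pass either crosses this cable as a whole or is disjoint from it. So by Lemma \ref{lbox} we can slide $\Xi_1,\Xi_2,\dots$ in turn to the start of the braid, where $\Theta$ absorbs them by \eqref{exi}. This gives
\begin{align*}
(P_{\pi_l}\Xi_l)\cdots(P_{\pi_1}\Xi_1)\Theta&\simeq(P_b\Theta)^{\vee(k!)^l},\\
\Theta(\Xi_1P_{\pi_1}^{-1})\cdots(\Xi_lP_{\pi_l}^{-1})&\simeq(\Theta P_b^{-1})^{\vee(k!)^l}.
\end{align*}
Let $d$ be $k-1$ times the sum of the signs of the passes. By Lemma \ref{lpass}, $P_b\Theta[-d]$ and $\Theta P_b^{-1}[d]$ are retracts of flat objects, hence flat. So $C_b=P_bC_0[-d]$ is flat, and by Proposition \ref{pcup}(a),
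$$\Map(C_b,A)\simeq(\Theta P_b^{-1}A[d])(c_0)$$
is free for flat $A$. Its rank is as stated because braids act orthogonally on characters. In particular,
\begin{equation}\label{eproj}
[C_b,A[1]]=0\quad\text{for all flat }A.
\end{equation}

The character shows that $C_b(c)$ has rank one if $c$ is injective on each part of the partition of $b$, and is zero otherwise. The same holds for $C_{b'}$. Choose such a $c$ with $\ell(c)$ minimal. Restriction to the closure of $Y_c$ gives maps
$$C_b\to M_c\leftarrow C_{b'}$$
with flat fibers. By \eqref{eproj} for $b$ and $b'$, there are maps $C_b\to C_{b'}$ and $C_{b'}\to C_b$ over $M_c$. Both composites are the identity on the stalk at $y_c$. Both endomorphism rings are isomorphic to $R_{kn}/J$, in which every element is an integer plus a nilpotent element. So each composite is $1$ plus a nilpotent element, and is invertible.
\end{proof}

\section{State spaces and their lifts}\label{sstate}

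\subsection{Recognizing the state spaces}

In this subsection $R=R_n$. Put
$$A_n=R/(x_1^k,\dots,x_n^k),\qquad\nu(\bi)=\operatorname{tr}\big((1-s_{i_1})\cdots(1-s_{i_l})\big),$$
where the trace is taken on $(\Z^k)^{\otimes n}$. A word $\bi$ determines a closed web: take $n$ concentric circles and, for each letter $i$, merge the strands $i$ and $i+1$ along a thick edge. In the basis $(-1)^{\ell(c)}c$, the matrices $1-s_i$ have entries $0$ and $1$, and one sees that $\nu(\bi)$ is the number of $k$-colorings of this web.

We need the following standard properties of the integral $sl_k$ state spaces of these webs.

\begin{theorem}\label{tfoam}
The state space of the web of $\bi$ is free abelian of rank $\nu(\bi)$. For the empty word it is $A_n$, with $x_i$ acting as a dot on the $i$th circle. The state spaces are the values on the $B_\bi$ of an additive functor $\Phi_k$ on $\cB_n$, which takes $m$ and $z$ to the unzip and zip maps, up to sign.
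\end{theorem}

For the state spaces and their ranks, see \cite{qr,rw}. The functor is that of Mackaay and Vaz \cite{mv,vaz}; see also \cite{qr,krw}. It is defined by assigning integral foams to the generators of Elias and Khovanov \cite{ek}, whose presentation of the Bott--Samelson bimodules is valid over $\Z$ \cite{abe}.

These properties determine $\Phi_k$:

\begin{proposition}\label{precog}
Let $\Phi$ be an additive functor from $\cB_n$ to abelian groups, and let $r\geq1$. Suppose that $\Phi(R)\cong A_n^{\oplus r}$ as an $R$-module, and that each $\Phi(B_\bi)$ is free of rank $r\nu(\bi)$. Then $\Phi(B_\bi)$ is spanned by the images of $\Phi(R)$ under the maps $R\to B_\bi$, and $\Phi\cong\Phi_k^{\oplus r}$.
\end{proposition}

\begin{proof}
Let $\varepsilon:R\to\Z$ take the coefficient of $(x_1\cdots x_n)^{k-1}$. It defines a perfect form on $A_n$. Fix a prime $p$. For $B\in\cB_n$, let $\rho(B)$ be the rank modulo $p$ of the pairing
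$$\Hom(B,R)\times\Hom(R,B)\to\Z,\qquad(g,f)\mapsto\varepsilon(gf).$$
Consider the natural maps
\begin{equation}\label{eimage}
\Hom(R,B)\otimes\Phi(R)\to\Phi(B)\to\Hom_\Z(\Hom(B,R),\Phi(R)).
\end{equation}
Their composite depends only on the $R$-module $\Phi(R)$, and its rank modulo $p$ is $r\rho(B)$. Hence $\rho(B_\bi)\leq\nu(\bi)$.

It suffices to prove equality for every $p$. For then, when $B=B_\bi$, the first map in \eqref{eimage} is onto and the second is injective. So $\Phi(B_\bi)$ is naturally the image of the composite, and the same applies to $\Phi_k^{\oplus r}$.

We first show that $\rho(B_i\otimes_RB)=\rho(B\otimes_RB_i)$. Put $R'=R^{s_i}$ and $\alpha=x_i-x_{i+1}$, so that $B_i\otimes_RB=R\otimes_{R'}B$. By the Frobenius adjunctions, the maps $f:R\to R\otimes_{R'}B$ correspond to the elements $b\in B$ commuting with $R'$, via
$$f(1)=x_i\otimes b-1\otimes bx_{i+1}.$$
Likewise, the maps $g:R\otimes_{R'}B\to R$ correspond to the $R'$-bimodule maps $\lambda:B\to R'$, via $\lambda(b)=\partial_ig(1\otimes b)$. We have $gf=\alpha\,g(1\otimes b)$. Now $\varepsilon$ is symmetric, so it vanishes on $\alpha R'$. Also $h-x_i\partial_ih\in R'$ for every $h\in R$. Thus
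$$\varepsilon(gf)=\varepsilon(\alpha x_i\lambda(b)).$$
This description of the pairing does not distinguish left from right, so it applies to $B\otimes_RB_i$ as well.

Next, $\rho$ is additive on direct sums, and over $\Z$ we have the standard isomorphisms \cite{ek}
\begin{gather*}
B_{(i,i)}\cong B_i\oplus B_i,\qquad B_{(i,j)}\cong B_{(j,i)}\quad(|i-j|>1),\\
B_{(i,i+1,i)}\oplus B_{i+1}\cong B_{(i+1,i,i+1)}\oplus B_i.
\end{gather*}
These are the defining relations of $\Z[\Sigma_n]$ in the generators $1-s_i$. So $\rho$, like $\nu$, defines a trace on $\Z[\Sigma_n]$. Every permutation is conjugate to some $s_{i_1}\cdots s_{i_l}$ with $i_1<\dots<i_l$. Therefore it is enough to compare $\rho$ and $\nu$ on strictly increasing words. (This reduction is a form of Wu's induction \cite{wu}.)

For such a word, expanding the trace gives $\nu(\bi)=k^{n-l}(k-1)^l$. Taking $f$ and $g$ to be polynomial multiples of $z\otimes\dots\otimes z$ and $m\otimes\dots\otimes m$, we see that $\rho(B_\bi)$ is at least the rank of multiplication by
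$$D=\prod_j(x_{i_j}-x_{i_j+1})$$
on $A_n/p$. In the lexicographic order with $x_n>\dots>x_1$, the leading term of $D$ is $\pm\prod_jx_{i_j+1}$. There are $k^{n-l}(k-1)^l$ monomials whose product with this term is nonzero in $A_n$. Their products with $D$ have distinct leading terms, so they are independent in $A_n/p$. Hence $\rho(B_\bi)\geq\nu(\bi)$.
\end{proof}

\begin{definition}
A {\em lift of multiplicity $r$} is an exact functor $X$ from $\cH_n$ to spectra such that each $X(T_\bi)$ is free of rank $r\nu(\bi)$, and $\pi_0X(e)\cong A_n^{\oplus r}$ as an $R$-module.
\end{definition}

For a lift $X$, Proposition \ref{precog} applies to the functor $B_\bi\mapsto\pi_0X(T_\bi)$. In particular,
\begin{equation}\label{espan}
\pi_0X(T_\bi)\text{ is spanned by images of }\pi_0X(e).
\end{equation}
We also note that finitely generated projective $A_n$-modules are free, because $A_n$ is a nilpotent extension of $\Z$.

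\begin{lemma}\label{lcancel}
Let $X$ be a lift of multiplicity one, and let $X'$ be an exact functor with $X^{\vee r}\simeq X'^{\vee r}$ for some $r\geq1$. Then $X\simeq X'$. The same holds for functors on $\cH_n\times\cH_{n'}$ which are exact in each variable, if $X$ is the smash product of two lifts of multiplicity one.
\end{lemma}

\begin{proof}
The functor $X'$ is a retract of $X^{\vee r}$. So it satisfies \eqref{espan}, each $X'(T_\bi)$ is free of the same rank as $X(T_\bi)$, and $\pi_0X'(e)\cong A_n$. The given equivalence is a matrix of natural transformations $X\to X'$. At $e$ it induces an invertible matrix over $A_n$, whose constant terms form an invertible matrix over $\Z$. So some integer combination $\phi:X\to X'$ of the entries has constant term $1$, and is therefore an isomorphism on $\pi_0X(e)$.

By \eqref{espan}, $\phi$ maps $\pi_0X(T_\bi)$ onto $\pi_0X'(T_\bi)$. The ranks agree, so $\phi$ is an equivalence on every $T_\bi$, and hence on $\cH_n$. The proof in two variables is the same, since \eqref{espan} passes to tensor products and $A_n\otimes A_{n'}=A_{n+n'}$.
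\end{proof}

\subsection{Nested cups}

Write the $j$th of the $n$ cables as $v_jr_j$, where $v_j$ is its first strand and $r_j$ consists of the other $k-1$ strands, which we call its {\em return strands}.

Suppose that the cables are totally ordered by ``height''. Call a braid {\em layered} if it has a diagram in which strands of the same cable do not cross, and strands of a higher cable always pass over those of a lower one. A layered braid is determined by the order and its permutation: put the cables in parallel planes, and interpolate linearly in each plane.

The {\em nesting braid} of an order is the layered braid
$$v_1r_1\,v_2r_2\cdots v_nr_n\ \longmapsto\ v_1\cdots v_n\,r_n\cdots r_1.$$
It is admissible. Indeed, we can move the strands of $r_1$ one at a time across the cables $2,\dots,n$, then those of $r_2$ across the cables $3,\dots,n$, and so on.

Let $b=b_n$ be the nesting braid of the {\em standard} order, in which cable $j$ is higher than cable $j+1$. Put $C=C_b$. For $K\in\cH_n$, put $\widehat K=P_b^{-1}(K\boxtimes e)P_b\in\cH_{kn}$ and
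$$F_n(K)=\Map(C,(K\boxtimes e)C)\simeq E_n(\widehat K).$$

\begin{proposition}\label{pclosure}
The functor $F_n$ is a lift of multiplicity $(k-1)!^n$. There are natural equivalences
$$F_{n+n'}(K\boxtimes K')\simeq F_n(K)\wedge F_{n'}(K'),\qquad F_n(P_i^{-1}KP_i)\simeq F_n(K).$$
\end{proposition}

\begin{proof}
The braid $b_{n+n'}$ is obtained by performing $b_n$ and $b_{n'}$ side by side, and then moving all the return strands of the first $n$ cables over the last $kn'$ strands. This holds because both braids are layered and have the same permutation. By Lemma \ref{lbox}, $\widehat{K\boxtimes K'}\simeq\widehat K\boxtimes\widehat{K'}$ naturally. The first equivalence now follows from Proposition \ref{pcup}(b).

By Proposition \ref{pcup}(c), $\pi_0F_1(e)$ is the coinvariant algebra $R_k/J$. This is the cohomology of the full flag manifold of $\C^k$, which is free of rank $(k-1)!$ over $H^*(\C P^{k-1})=\Z[x_1]/(x_1^k)$. By the first equivalence, $\pi_0F_n(e)$ is free of rank $(k-1)!^n$ over $A_n$.

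Next, we can write $\ch C=\sum_a a\otimes\xi_a$, where $a$ runs over the colorings of $v_1\cdots v_n$. Here $\xi_a$ is a signed sum of the $(k-1)!^n$ colorings in which each $r_j$ carries all the colors other than $a_j$. These vectors are pairwise orthogonal. By Proposition \ref{punique}, $F_n(T_\bi)$ is free of rank
$$\big(\ch C,\,(1-s_{i_1})\cdots(1-s_{i_l})\ch C\big)=(k-1)!^n\,\nu(\bi).$$

It remains to construct the second equivalence. Let $\kappa$ be the braid which moves cable $i$ over cable $i+1$. Let $b'$ be the nesting braid for the standard order with the heights of $i$ and $i+1$ exchanged. In $b'\kappa$, the original cables have their standard heights, and they end in the position
$$\cdots v_{i+1}v_i\cdots r_ir_{i+1}\cdots.$$
Let $\gamma$ then move $r_i$ over $r_{i+1}$. We have
$$\sigma_ib=\gamma\,b'\kappa,$$
since both sides are layered for the standard order and have the same permutation.

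The braid $\kappa$ is admissible and has the same partition as the identity. Also, $b'$ has the same partition as $b$. By Proposition \ref{punique}, therefore, up to shifts,
$$P_iC\simeq P_\gamma P_{b'}P_\kappa C_0\simeq P_\gamma P_{b'}C_0\simeq P_\gamma C.$$
The braid $\gamma$ involves only return strands, so $P_\gamma$ commutes with $K\boxtimes e$, naturally in $K$. Hence
\begin{align*}
F_n(P_i^{-1}KP_i)&\simeq\Map(P_iC,(K\boxtimes e)P_iC)\\
&\simeq\Map(P_\gamma C,(K\boxtimes e)P_\gamma C)\simeq F_n(K).\qedhere
\end{align*}
\end{proof}

\subsection{Removing the multiplicity}

\begin{theorem}\label{tlift}
There is a lift $X_n$ of multiplicity one, unique up to equivalence, with $F_n\simeq X_n^{\vee(k-1)!^n}$. There are natural equivalences
\begin{align}
X_{n+n'}(K\boxtimes K')&\simeq X_n(K)\wedge X_{n'}(K'),\label{eprod}\\
X_n(P_i^{-1}KP_i)&\simeq X_n(K).\label{econj}
\end{align}
\end{theorem}

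\begin{proof}
Identify $F_n(K)$ with $\Map(C_0,\widehat KC_0)$, and $\pi_0F_n(e)$ with $R/J$, where now $R=R_{kn}$. Precomposition with endomorphisms of $C_0$ gives natural endomorphisms of $F_n$ which induce all multiplication operators on $R/J$.

We claim that $\partial_j$ is also induced by a natural endomorphism, whenever $j$ and $j+1$ are return strands of the same cable. Consider the bimodule maps
$$\Omega\to B_j\otimes\Omega\to\Omega,\qquad f\otimes h\mapsto f\otimes1\otimes h,\quad f\otimes g\otimes h\mapsto f\partial_jg\otimes h,$$
in the variables of that cable. They induce maps $\eta:C_0\to T_jC_0$ and $\mu:T_jC_0\to C_0$ such that
$$\mu\circ T_j(g)\circ\eta=\partial_jg\qquad\text{for }g\in R/J=[C_0,C_0].$$
The braid $b$ is a product of block crossings which keep the strands $j$ and $j+1$ together. So by Lemma \ref{lbox}, $P_bT_jP_b^{-1}\simeq T_{j'}$ for some $j'>n$, and this commutes with $K\boxtimes e$. We obtain a natural equivalence $\theta_K:T_j\widehat K\to\widehat KT_j$. After composing with an automorphism of $T_j$, we may assume that $\theta_e$ is the identity. Then
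$$\phi\mapsto\widehat K(\mu)\circ\theta_K\circ T_j(\phi)\circ\eta$$
is the required endomorphism of $F_n$.

Let $W=(\Sigma_{k-1})^n$ permute the return strands within each cable, and let $r=|W|$. Choose bases $f_a$ and $f_a^*$ of $R$ over $R^W$ which are dual with respect to $\partial_W$. The operators
$$g\mapsto f_a\,\partial_W(f_{a'}^*g),\qquad1\leq a,a'\leq r,$$
form a full system of matrix units on $R$, and they preserve $J$. By the claim, their actions on $R/J$ are induced by natural endomorphisms $e_{aa'}$ of $F_n$. By \eqref{espan}, the $e_{aa'}$ act as matrix units on every $\pi_0F_n(T_\bi)$.

Let $X_n$ be the telescope of $e_{11}$. It is an exact functor, and $X_n(T_\bi)$ is free with $\pi_0$ equal to the image of $e_{11}$. The maps $e_{1a}$ followed by $F_n\to X_n$ define $F_n\to X_n^{\vee r}$. This is an equivalence on each $T_\bi$, and so on $\cH_n$. It follows that $X_n$ is a lift of multiplicity one. Uniqueness, \eqref{eprod} and \eqref{econj} follow from Lemma \ref{lcancel} and Proposition \ref{pclosure}.
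\end{proof}

\section{The Khovanov cube and the Markov moves}\label{scube}

\subsection{The homotopy type}

Let $\beta=\sigma_{i_1}^{\epsilon_1}\cdots\sigma_{i_l}^{\epsilon_l}$ be a braid word on $n$ strands, with closure $L$. Assign to $\sigma_i$ the arrow $m:B_i\to R$, in homological degrees $1$ and $0$. Assign to $\sigma_i^{-1}$ the arrow $z:R\to B_i$, in degrees $0$ and $-1$. The tensor product of these arrows is an $l$-cube in $\cB_n$, and its image under $\Phi_k$ is the $sl_k$ cube of resolutions. The homology of the total complex is the integral $sl_k$ Khovanov homology of $L$, summed over the quantum grading. Other conventions differ from this one by mirroring $L$, or by reversing or shifting the grading.

In the same way, the convolution of the arrows $m:T_i\to e$ and $z:e\to T_i$ is an $l$-cube in the $\infty$-category $\cH_n$. We call its image under $X_n$ the {\em Khovanov cube} of $\beta$. Let $\cX_k(\beta)$ be the spectrum obtained from it by taking cofibers in the directions with $\epsilon_j=1$ and fibers in the others. By \eqref{eskein} and exactness,
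\begin{equation}\label{etotal}
\cX_k(\beta)\simeq X_n(P_\beta).
\end{equation}

\begin{theorem}\label{tmain}
Let $k\geq2$.

(a) The vertices of the Khovanov cube are finite wedges of copies of $S$, and its homology is the $sl_k$ cube of resolutions. The spectrum $\cX_k(\beta)$ is finite, and has a cell structure whose cellular chain complex is the integral $sl_k$ Khovanov complex. In particular, its homology with any coefficients is the $sl_k$ Khovanov homology of $L$.

(b) The stable homotopy type $\cX_k(L)=\cX_k(\beta)$ depends only on the oriented link $L$.

(c) For a split union, $\cX_k(L\sqcup L')\simeq\cX_k(L)\wedge\cX_k(L')$.
\end{theorem}

\begin{proof}
The first sentence of (a) follows from Theorem \ref{tlift} and Proposition \ref{precog}. Filter the totalization by the homological degree of the vertices. The $j$th layer is a finite wedge of $j$-spheres, and the connecting maps are the signed sums of the edge maps. This proves (a).

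By \eqref{etotal} and Proposition \ref{phecke}, $\cX_k(\beta)$ depends only on the braid. By \eqref{econj}, it depends only on its conjugacy class. By Markov's theorem, (b) now follows from Lemma \ref{lstab} below. Part (c) follows from \eqref{eprod}.
\end{proof}

\subsection{Stabilization}

\begin{lemma}\label{lstab}
For $K\in\cH_n$, we have $X_{n+1}((K\boxtimes e)P_n^{\pm1})\simeq X_n(K)$.
\end{lemma}

\begin{proof}
The spectrum $X_1(e)$ is free, with $\pi_0=\Z[y]/(y^k)$. Let $S\to X_1(e)$ represent $1$, and let $X_1(e)\to S$ represent the coefficient of $y^{k-1}$. Together with \eqref{eprod} and \eqref{eskein}, these give natural transformations
\begin{gather}
X_n(K)\to X_n(K)\wedge X_1(e)\to X_{n+1}((K\boxtimes e)P_n),\label{eplus}\\
X_{n+1}((K\boxtimes e)P_n^{-1})\to X_n(K)\wedge X_1(e)\to X_n(K).\label{eminus}
\end{gather}
All the functors are exact and take values in finite spectra. So it suffices to show that both composites are isomorphisms on homology when $K=T_\bi$.

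Put $V=\pi_0X_n(T_\bi)$ and $V'=\pi_0X_{n+1}((T_\bi\boxtimes e)T_n)$. The partial trace of $1-s_n$ over the last tensor factor is $k-1$, so $V'$ is free of rank $(k-1)\operatorname{rank}V$. The maps $z$ and $m$ induce
$$V[y]/(y^k)\xrightarrow{z}V'\xrightarrow{m}V[y]/(y^k).$$
The composite is $x-y$, where $x$ is the right action of $x_n$ on $V$. By \eqref{espan}, $x^k=0$.

The inclusion of $V$ as the constant polynomials therefore induces an isomorphism onto the cokernel of $x-y$. So the image of $x-y$ is a direct summand whose rank equals that of $V'$. As $x-y$ factors through $V'$, it follows that $m$ is injective with this same image, and that $z$ is onto with the same kernel as $x-y$.

Hence the cofiber of $m$ has homology $\operatorname{coker}(x-y)$, in degree $0$, and \eqref{eplus} is an isomorphism on homology. The fiber of $z$ has homology
$$\ker(x-y)=\Big\{\sum_{j=0}^{k-1}(x^{k-1-j}v)\,y^j\ \Big|\ v\in V\Big\},$$
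in degree $0$. The coefficient of $y^{k-1}$ maps this isomorphically to $V$, so \eqref{eminus} is an isomorphism on homology as well.
\end{proof}

\noindent
{\bf Comment:} The invariant is not in general a wedge of Moore spectra, as the following argument from \cite{lls} shows. For $k=2$, the homology of a trefoil $L$ has a summand $\Z/2$, so $\cX_2(L)$ has a mod $2$ cohomology class $a$ with $Sq^1a\neq0$. By Theorem \ref{tmain}(c) and the Cartan formula, $Sq^2(a\times a)\neq0$ in the cohomology of $\cX_2(L\sqcup L)$.

\end{document}
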